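\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Fol}{Fol}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title[A Selberg-type theorem for word balls]{A Selberg-type theorem for word balls in acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an acylindrically hyperbolic group with an arbitrary finite generating set. We find a finite index subgroup $\Gamma_0$ such that the uniform averages over word spheres and word balls decay exponentially in every unitary representation in which $\Gamma_0$ has a spectral gap, at a rate depending only on the gap. Consequently, word balls equidistribute in congruence quotients with a uniform exponential error term. This makes the affine sieve and the large sieve available for counting in Cayley graphs, including those of mapping class groups.

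The theorem follows from uniform spectral bounds for twisted transfer operators attached to a coding of geodesic words. Following an idea of Sarkar, we obtain these bounds by showing that the return trajectory subgroups of the coding have finite index.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Historical background}
One consequence of Selberg's $\frac{3}{16}$ theorem is that the matrices in a large norm ball of $\SL_2(\mathbb Z)$ equidistribute modulo $q$, with a power saving whose exponent does not depend on $q$. Another is that the congruence quotients of $\SL_2(\mathbb Z)$ form expanders. The second statement is now known for Zariski dense subgroups of semisimple groups and square-free moduli by Golsefidy--Varj\'u \cite{GV12}. However, a sieve requires a statement of the first kind, and passing from expansion to equidistribution depends on how the group is ordered.

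For norm balls in convex cocompact thin groups, this passage was made by Bourgain--Gamburd--Sarnak \cite{BGS11}, Oh--Winter \cite{OW16}, and Sarkar \cite{Sar20}. For random walks it is immediate. That is the model used for random $3$-manifolds by Dunfield--Thurston \cite{DT06} and for sieving in mapping class groups by Rivin \cite{Riv08}, Kowalski \cite{Kow10}, and Lubotzky--Meiri \cite{LM12}.

The most intrinsic ordering of a finitely generated group is by word length, with each element counted once. For a free group with a free basis, the spherical averages are polynomials in the random walk operator, a fact used in \cite{BGS10}. No such relation holds in general. Kowalski \cite[Section 6.1]{Kow10} points to the lack of knowledge about word balls as the reason for working with random walks in mapping class groups. We are thus led to the following problem.

\begin{problem}
\label{prob}
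Given a group with a finite generating set and an expanding family of finite quotients, do word balls equidistribute in these quotients at a uniform exponential rate?
\end{problem}

We solve Problem \ref{prob} for all acylindrically hyperbolic groups. The answer is affirmative apart from an obstruction which comes from a single finite quotient. This class contains the nonelementary hyperbolic and relatively hyperbolic groups, the nonelementary discrete subgroups of $\SO(n, 1)$, the mapping class groups $\Mod_g$ for $g \geq 1$, and $\Out(F_r)$ for $r \geq 2$ (see \cite{Osi16}).

\subsection{Main result}
Let $\Gamma$ be an acylindrically hyperbolic group with a finite symmetric generating set $S$. Denote by $|\gamma|$ the word length, by $\Sigma_n$ and $B_n$ the sphere and the closed ball of radius $n$, and by $\sigma_n$ the uniform probability measure on $\Sigma_n$. For a unitary representation $(\pi, \mathcal H)$ of $\Gamma$, write
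\[
\pi(\sigma_n) = \frac{1}{\#\Sigma_n}\sum_{\gamma \in \Sigma_n} \pi(\gamma).
\]
For a finite set $S_0 \subset \Gamma$ and $\kappa \in (0, 1]$, we say that $\pi$ has an \emph{$(S_0, \kappa)$-gap} if $\max_{s \in S_0}\|\pi(s)\xi - \xi\| \geq \kappa\|\xi\|$ for all $\xi \in \mathcal H$.

\begin{theorem}
\label{thm:main}
There exist a finite index normal subgroup $\Gamma_0 \lhd \Gamma$ with a finite symmetric generating set $S_0$, and constants $C, c > 0$, such that for all $\kappa \in (0, 1]$, unitary representations $\pi$ of $\Gamma$ with an $(S_0, \kappa)$-gap, and $n \geq 0$, we have
\[
\|\pi(\sigma_n)\|_{\mathrm{op}} \leq C\kappa^{-C}e^{-c\kappa^2 n}.
\]
The same holds for the uniform probability measure on $B_n$.
\end{theorem}

\begin{remark}
The subgroup $\Gamma_0$ is unavoidable, and not only because of parity. Let $Q$ be a nontrivial finite group and generate $F_2 \times Q$ by a free basis, its inverses, and $Q \setminus \{1\}$. For $n \geq 2$, the image of $\sigma_n$ in $Q$ gives the identity mass $\frac{3}{\#Q + 2} \neq \frac{1}{\#Q}$. Our proof gives no explicit bound on $[\Gamma : \Gamma_0]$.
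\end{remark}

\begin{remark}
Theorem \ref{thm:main} relates to earlier results as follows.
\begin{enumerate}
\item For hyperbolic groups, geodesic words are coded by Cannon's finite automaton \cite{Can84}. It was used to prove Ces\`aro convergence of spherical averages \cite{BKK12,PS13} and to show that infinite index subgroups have density zero \cite{GMM18}.
\item Coulon--Dal'Bo--Sambusetti \cite{CDS18} and Coulon--Dougall--Schapira--Tapie \cite{CDST18} derive growth gaps from spectral gaps for groups acting properly on hyperbolic spaces. They work with representations preserving a positive cone, whereas Problem \ref{prob} calls for cancellation.
\item For arbitrary word metrics on mapping class groups and acylindrically hyperbolic groups, the closest works are those of Choi \cite{Cho24} on genericity and Ding--Yang \cite{DY26a,DY26b} on exponential genericity and growth tightness. They give upper bounds for exceptional sets, but no asymptotic counts in residue classes.
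\end{enumerate}
\end{remark}

\subsection{Applications}
All of the following statements also hold for balls. Let $\mathbf G < \SL_d$ be a connected, simply connected, semisimple group over $\mathbb Q$, and let $\Phi: \Gamma \to \mathbf G(\mathbb Z)$ be a homomorphism with Zariski dense image. The first application is the analogue of Selberg's theorem.

\begin{theorem}
\label{thm:congruence}
There exist $\eta, C > 0$ and $q_0 \in \mathbb N$ such that for all square-free $q$ coprime to $q_0$, $x \in \mathbf G(\mathbb Z/q\mathbb Z)$, and $n \geq 0$, we have
\[
\left|\sigma_n\{\gamma: \Phi(\gamma) \equiv x \bmod q\} - \frac{1}{\#\mathbf G(\mathbb Z/q\mathbb Z)}\right| \leq Ce^{-\eta n}.
\]
If $\Phi(\Gamma)$ has property (T), then $q$ need not be square-free.
\end{theorem}

The second application is the affine sieve. Let $F_1, \dotsc, F_r$ be integer polynomials in the matrix entries whose zero sets in $\mathbf G$ are distinct absolutely irreducible hypersurfaces, and let $F = F_1 \dotsb F_r$.

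\begin{theorem}
\label{thm:sieve}
There exist $C_1, C_2, M > 0$ such that for all large $n$, we have
\begin{align*}
\sigma_n\{\gamma: |F_j(\Phi(\gamma))| \text{ is prime for all } j\} &\leq C_1n^{-r};\\
\sigma_n\{\gamma: F(\Phi(\gamma)) \text{ has at most $M$ distinct prime factors}\} &\geq C_2n^{-r}.
\end{align*}
\end{theorem}

The third application transfers results of \cite{Riv08,DT06} from random walks to counting. For $\gamma \in \Mod_g$, let $M_\gamma$ be the closed $3$-manifold obtained by gluing two genus $g$ handlebodies along $\gamma$.

\begin{theorem}
\label{thm:mcg}
Let $\Gamma = \Mod_g$ for $g \geq 2$, with any finite symmetric generating set. There exist $\eta, C > 0$ and $q_0 \in \mathbb N$ such that for all $n \geq 0$, the following hold.
\begin{enumerate}
\item For all primes $p \nmid q_0$, we have
\[
\left|\sigma_n\{\gamma: H_1(M_\gamma, \mathbb F_p) = 0\} - \prod_{i = 1}^g \frac{1}{1 + p^{-i}}\right| \leq Cp^Ce^{-\eta n}.
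\]
\item Outside a set of $\sigma_n$-measure at most $Ce^{-\eta n}$, the manifold $M_\gamma$ is a rational homology sphere, and the characteristic polynomial of $\gamma$ on the first homology of the surface is irreducible over $\mathbb Q$.
\end{enumerate}
\end{theorem}

\subsection{Outline of the proof of Theorem \ref{thm:main}}
We first recall the mechanism of \cite{Sar20}, which builds on that of Bourgain--Kontorovich--Magee \cite{BKM15}. Trajectories of a coding which have the same endpoints and the same length differ by elements of $\Gamma$, and these differences generate a \emph{return trajectory subgroup}. A twisted transfer operator can fail to contract only if this subgroup almost fixes a vector. Sarkar proves geometrically that the subgroup has finite index, so that expansion applies to it.

Two ingredients are missing in our setting. The first is a coding, since the Cayley graph need not be hyperbolic. We use an auxiliary hyperbolic space $X$. By acylindricity, two paths in $\Gamma$ which quickly traverse the same long segment of $X$ come close to each other in $\Gamma$. We cut a geodesic word at the times which lie in no subword moving slowly in $X$. Every competing geodesic passes near the cuts, so Cannon's argument applies there. The outcome is a graph with finitely many vertices and countably many edges, whose lengths have an exponential tail.

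The second ingredient is the finite index property. The proof in \cite{Sar20} uses convex cocompactness and limit sets, and we replace it by counting. If the loops of the coding generated a subgroup of infinite index, then a suitable element inserted between two random loops would leave a mark whose position could be detected from the product. Varying the position would produce more elements than a ball can hold. A second count shows that the length of loops does not extend to a homomorphism. These two facts give the finite index property, and an energy identity turns it into spectral bounds.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains the geometric lemmas and Section \ref{sec:count} the counting estimates. We construct the coding in Section \ref{sec:coding}. In Section \ref{sec:transfer}, we reduce Theorem \ref{thm:main} to uniform spectral bounds. The finite index property is proved in Section \ref{sec:return}. Section \ref{sec:proofs} derives the spectral bounds and the applications.

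\section{Preliminaries}
\label{sec:prelim}
\subsection{Acylindrical actions}
Fix a nonelementary acylindrical action of $\Gamma$ on a geodesic hyperbolic space $X$ and a point $o \in X$. Put $\|g\| = d(o, go)$, and rescale the metric so that $\|g\| \leq |g|$ for all $g \in \Gamma$. The Gromov product $(g|h) = \frac{1}{2}(\|g\| + \|h\| - \|g^{-1}h\|)$ satisfies
\[
0 \leq (g|h) \leq \|g\|, \qquad (g|h) + (g^{-1}|g^{-1}h) = \|g\|.
\]
Hyperbolicity provides $\delta \geq 0$ such that
\begin{equation}
\label{eq:hyp}
(g|k) \geq \min\{(g|h), (h|k)\} - \delta \qquad \text{for all $g, h, k \in \Gamma$}.
\end{equation}
Acylindricity provides, for all $\epsilon > 0$, constants $L_\epsilon$ and $N_\epsilon$ such that
\begin{equation}
\label{eq:acyl}
\#\{z \in \Gamma: \|z\| \leq \epsilon, \ \|g^{-1}zg\| \leq \epsilon\} \leq N_\epsilon \qquad \text{whenever $\|g\| \geq L_\epsilon$}.
\end{equation}
By \cite[Theorem 1.1]{Osi16}, $\Gamma$ contains infinitely many independent loxodromic elements. In particular, $\omega = \lim_{n \to \infty} \frac{1}{n}\log \#\Sigma_n$ is positive.

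For $x \in \Gamma$, define $\varphi_x(g) = (g|x)$ and $\psi_x(g) = \|g\| - (g|x) \geq 0$. They measure the position of $go$ along a geodesic $[o, xo]$ and its distance from it. Note that $|\varphi_x(g) - \varphi_x(h)| \leq \|g^{-1}h\|$. By \eqref{eq:hyp}, we have $(g|h) \geq \min\{\varphi_x(g), \varphi_x(h)\} - \delta$. If $|\varphi_x(g) - \varphi_x(h)| > \delta$, then \eqref{eq:hyp} also gives $(g|h) \leq \min\{\varphi_x(g), \varphi_x(h)\} + \delta$. Hence
\begin{align}
\label{eq:upper}
\|g^{-1}h\| &\leq \psi_x(g) + \psi_x(h) + |\varphi_x(g) - \varphi_x(h)| + 2\delta;\\
\label{eq:lower}
\|g^{-1}h\| &\geq \psi_x(g) + \psi_x(h) - \delta \qquad \text{if $|\varphi_x(g) - \varphi_x(h)| > \delta$}.
\end{align}

The following is a version of a familiar extension lemma (cf.\ \cite{Yan19,FS23}).

\begin{lemma}
\label{lem:extension}
There exist $K, C > 0$, a set $T \subset \Gamma$ with three elements, and a map $\tau: \Gamma^2 \to T$ such that
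\begin{enumerate}
\item $(g^{-1}|\tau(g, h)h) \leq K$ for all $g, h \in \Gamma$;
\item for all $x \in \Gamma$ and $r \geq 0$, at most $C(r + 1)$ pairs $(g, h)$ satisfy $\|g\| \leq r$ and $g\tau(g, h)h = x$.
\end{enumerate}
Moreover, $T$ can be chosen inside any given finite index subgroup.
\end{lemma}

\begin{proof}
Fix independent loxodromic elements $f_1, f_2, f_3$. There exists $K_0$ such that $(f_i^m|f_j^m) \leq K_0$ for all $i \neq j$ and $m \in \mathbb Z$. Fix $K = K_0 + 2\delta$ and $\epsilon = 5K + 2\delta + 1$. Let $T = \{f_1^m, f_2^m, f_3^m\}$, where $m$ is so large that $\|\tau\| > \max\{2K, L_\epsilon\}$ for all $\tau \in T$. Taking $m$ sufficiently divisible gives the last assertion.

Let $g, h \in \Gamma$. By \eqref{eq:hyp}, each of the inequalities $(g^{-1}|\tau) \leq K - \delta$ and $(\tau^{-1}|h) \leq K - \delta$ fails for at most one $\tau \in T$. Choose $\tau = \tau(g, h)$ satisfying both. Since $(\tau|\tau h) = \|\tau\| - (\tau^{-1}|h) > K$, \eqref{eq:hyp} gives $(g^{-1}|\tau h) \leq K$. Symmetrically, $((g\tau)^{-1}|h) \leq K$. For $x = g\tau h$, these bounds read $\psi_x(g) \leq K$ and $\psi_x(g\tau) \leq K$. Also, $0 \leq \|g\| + \|\tau\| - \|g\tau\| \leq 2K$.

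Suppose that $(g', h')$ has the same $x$ and $\tau$, and that $\lfloor\|g'\|\rfloor = \lfloor\|g\|\rfloor$. By \eqref{eq:upper}, $z = g^{-1}g'$ satisfies $\|z\| \leq \epsilon$ and $\|\tau^{-1}z\tau\| \leq \epsilon$. Thus (2) follows from \eqref{eq:acyl} with $C = 3N_\epsilon$.
\end{proof}

\subsection{Paths and words}
A \emph{path} of length $n$ is a sequence $p(0), \dotsc, p(n)$ in $\Gamma$ with $p(t)^{-1}p(t + 1) \in S$. Geodesics are always taken in the word metric from now on. The path \emph{crosses} the interval $[j, j + \ell]$ for $\varphi_x$ if $\varphi_x(p(0)) \leq j$ and $\varphi_x(p(n)) \geq j + \ell$. Related uses of acylindricity to compare paths in $\Gamma$ and in $X$ appear in \cite{MS20,DY26a}.

\begin{lemma}
\label{lem:meeting}
There exists $c_0 > 0$ such that for all $\theta \geq 1$, there exist $\ell_0$ and $D$ with the following property. Suppose that two paths $p, p'$ of length at most $\theta\ell$ cross the same interval $I$ of length $\ell \geq \ell_0$ for some $\varphi_x$. Then there are at least $c_0\ell$ pairs $(t, t')$, no two with the same $t$ or the same $t'$, such that
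\[
|p(t)^{-1}p'(t')| \leq D, \qquad \varphi_x(p(t)) \in I, \qquad \varphi_x(p'(t')) \in I.
\]
\end{lemma}

\begin{proof}
Fix $b = \delta + 2$, $c_0 = \frac{1}{4b}$, $\Theta = 4\theta b$, and $\epsilon = 8\Theta + 4\delta + 1$. Fix $Q \in \mathbb N$ with $Qb - 1 \geq L_{2\epsilon}$, and $\ell_0 = 8Qb$. Write $I = [j, j + \ell]$ and $M = \lfloor \ell/b \rfloor \geq 8Q$.

For $0 \leq i \leq M$, let $t_i$ be the first time with $\varphi_x(p(t_i)) \geq j + ib$. Then $\varphi_x(p(t_i)) \leq j + ib + 1$, so the $t_i$ are strictly increasing. Define $t_i'$ in the same way for $p'$. The numbers $e_i = (t_{i + 1} - t_i) + (t_{i + 1}' - t_i')$ for $0 \leq i < M$ have sum at most $2\theta\ell \leq \Theta M$. By \eqref{eq:lower}, $\psi_x(p(t_i)) \leq t_{i + 1} - t_i + \delta$, and likewise for $p'$. Hence by \eqref{eq:upper}, $z_i = p(t_i)^{-1}p'(t_i')$ satisfies $\|z_i\| \leq e_i + 4\delta + 1$.

Call $0 \leq i < M - Q$ good if
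\[
e_i \leq 8\Theta, \qquad e_{i + Q} \leq 8\Theta, \qquad e_i + \dotsb + e_{i + Q - 1} \leq 8\Theta Q.
\]
Each condition fails for at most $M/8$ indices, so at least $M/2 \geq c_0\ell$ indices are good. For a good $i$, put $g = p(t_i)^{-1}p(t_{i + Q})$ and $g' = p'(t_i')^{-1}p'(t_{i + Q}')$. Then
\[
g, g' \in B_{8\Theta Q}, \qquad \|g'\| \geq L_{2\epsilon}, \qquad \|z_i\| \leq \epsilon, \qquad \|g^{-1}z_ig'\| = \|z_{i + Q}\| \leq \epsilon.
\]
For fixed $g$ and $g'$, applying \eqref{eq:acyl} to the quotient of two solutions shows that there are at most $N_{2\epsilon}$ possibilities for $z_i$. Thus $z_i$ lies in a finite set depending only on $\theta$.
\end{proof}

For a word $v$ over $S$, denote by $|v|$ its length, by $v^{-1}$ its formal inverse, by $\bar v \in \Gamma$ its value, and by $v_s \in \Gamma$ the value of its first $s$ letters. For $\rho \in (0, 1]$ and $R \geq 0$, we call $v$ \emph{$(\rho, R)$-escaping} if $\|v_s\| \geq \rho s$ for all $R \leq s \leq |v|$.

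\begin{lemma}
\label{lem:escaping}
There exists $C_\rho > 0$, independent of $R$, such that every $(\rho, R)$-escaping word $v$ satisfies $(v_s|v_t) \geq \rho s - C_\rho$ for all $R \leq s \leq t \leq |v|$.
\end{lemma}

\begin{proof}
We may assume $s < t$. For $i \geq R$, we have $(v_i|v_{i + 1}) \geq \rho i - 1$. Repeated bisection and \eqref{eq:hyp} give $(v_i|v_j) \geq \rho i - 1 - k\delta$ if $0 < j - i \leq 2^k$. Put $s_k = \min\{t, s + 2^k - 1\}$. Applying \eqref{eq:hyp} to $v_{s_k}, v_{s_{k + 1}}, v_t$ for $k = 0, 1, \dotsc$ in turn gives
\[
(v_s|v_t) \geq \rho s + \min_{k \geq 0}\{\rho(2^k - 1) - 1 - (2k + 1)\delta\}. \qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:bottleneck}
For all $\rho$, $R$, and $G \geq 0$, there exists $D$ such that if $u$ and $v$ are $(\rho, R)$-escaping words with $(\bar u|\bar v) \leq G$, then every geodesic from $\bar u$ to $\bar v$ meets $B_D$.
\end{lemma}

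\begin{proof}
Fix $K' = \rho R + C_\rho$ and $G' = (G + \delta + K')/\rho$. By Lemma \ref{lem:escaping}, $(u_s|\bar u)$ and $(v_s|\bar v)$ are at least $\rho s - K'$ for all $s$. It follows that $(u_s|\bar v) \leq G'$ for all $s$: this is trivial for $s \leq G'$ and follows from \eqref{eq:hyp} otherwise. Likewise, $(v_s|\bar u) \leq G'$.

Fix $D_0$ to be the $D$ from Lemma \ref{lem:meeting} for $\theta = 9/\rho$. Let $p$ be a geodesic from $\bar u$ to $\bar v$. Let $a$ and $b$ be minimal such that $u_a$ and $v_b$ are within word distance $D_0$ of $p$. By symmetry, assume $a \leq b$. Some subpath of $p$, possibly reversed, runs from within $D_0$ of $u_a$ to within $D_0$ of $v_b$. It has length at most $2b + 2D_0$, and along it $\varphi_{\bar v}$ goes from at most $G' + D_0$ to at least $\rho b - K' - D_0$.

If $b$ is large in terms of $\rho$, $R$, and $G$, then this subpath and the path $v_0, \dotsc, v_{b - 1}$ both have length at most $3b$ and cross $[\rho b/3, 2\rho b/3]$. Lemma \ref{lem:meeting} then contradicts the minimality of $b$. Thus $b$ is bounded, and $p$ meets $B_{b + D_0}$.
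\end{proof}

\section{Counting estimates}
\label{sec:count}
In this section, we prove the two estimates needed for the coding. The first uses a gluing argument of the kind found in \cite{Yan19,FS23}.

\begin{lemma}
\label{lem:growth}
There exist $C_0, A \geq 1$ such that for all $r \geq 0$ and $n \geq 0$, we have
\[
\sum_{\|\gamma\| \leq r} e^{-\omega|\gamma|} \leq C_0(r + 1), \qquad e^{\omega n} \leq \#\Sigma_n \leq Ae^{\omega n}.
\]
\end{lemma}

\begin{proof}
Let $w(N, r)$ be the part of the sum with $|\gamma| \leq N$, and let $b = \max_{\tau \in T}|\tau|$. By Lemma \ref{lem:extension}, there exists $C \geq 1$ such that
\[
w(N, r)^2 \leq C(r + b)w(2N + b, 2r + b).
\]
Hence $W(N, r) = \frac{w(N, r)}{2C(r + b)}$ satisfies $W(N, r)^2 \leq W(2N + b, 2r + b)$. Iterating gives
\[
W(N, r)^{2^k} \leq \sum_{|\gamma| \leq 2^k(N + b)} e^{-\omega|\gamma|} = e^{o(2^k)} \qquad \text{as $k \to \infty$}.
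\]
So $W(N, r) \leq 1$ for all $N$, which proves the first bound.

The sequence $a_n = e^{-\omega n}\#\Sigma_n$ is submultiplicative, so $a_n \geq 1$ by Fekete's lemma. Also $\sqrt{a_n} \leq \frac{1}{2}(a_k + a_{n - k})$ for $0 \leq k \leq n$. Averaging over $k$ and using the first bound with $r = n$ gives $\sqrt{a_n} \leq C_0$.
\end{proof}

The second estimate is in the spirit of the growth gaps in \cite{DY26b}.

\begin{lemma}
\label{lem:progress}
There exist $\rho \in (0, 1)$, $\eta_1 > 0$, and $C_1 \geq 1$ such that for all $n \geq 0$, we have $\#\{\gamma \in \Sigma_n: \|\gamma\| < 2\rho n\} \leq C_1e^{(\omega - \eta_1)n}$.
\end{lemma}

\begin{proof}
Fix $\lambda \in (0, 1)$ with $2(3C_0\lambda)^{1/8} \leq \frac{1}{2A}$. Apply Lemma \ref{lem:growth} with $r = 2\lambda N$ and average over $N < m \leq 2N$. This shows that there are arbitrarily large $m$ with
\begin{equation}
\label{eq:slow}
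\sigma_m\{\gamma: \|\gamma\| \leq \lambda m\} \leq 3C_0\lambda.
\end{equation}

We claim that $\epsilon_m = \sup_{x \in \Gamma}\sigma_m\{\gamma: (\gamma|x) \geq \lambda m/4\}$ tends to $0$. Given $x$, fix a geodesic $p_0$ from $1$ to an element of this subset of $\Sigma_m$. A geodesic from $1$ to any element of the subset crosses $[\lambda m/8, \lambda m/4]$ for $\varphi_x$. By Lemma \ref{lem:meeting} with $\theta = 8/\lambda$, for large $m$ it comes within $D$ of $p_0$ at some time $t \geq \lambda m/8$. So the subset has at most $(m + 1) \cdot \#B_D \cdot \#B_{(1 - \lambda/8)m} = o(e^{\omega m})$ elements, as claimed. Fix $m$ satisfying \eqref{eq:slow} and $2\epsilon_m^{\lambda/8} \leq \frac{1}{2A}$.

Let $Z_k = \gamma_1 \dotsb \gamma_k$, where the $\gamma_i$ are independent with law $\sigma_m$. Call step $i$ slow if $\|\gamma_i\| \leq \lambda m$, and backward if $(\gamma_i|Z_{i - 1}^{-1}) \geq \lambda m/4$. The increment
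\[
\|Z_i\| - \|Z_{i - 1}\| = \|\gamma_i\| - 2(\gamma_i|Z_{i - 1}^{-1})
\]
is always at least $-m$. It is at least $-\lambda m$ for a slow step, and at least $\lambda m/2$ for a step which is neither slow nor backward. So $\|Z_k\| \geq \lambda mk/8$ unless more than $k/8$ steps are slow or more than $\lambda k/8$ steps are backward. By a union bound over subsets of steps, each of these two events has probability at most $(2A)^{-k}$.

Finally, write $n = km + r$ with $0 \leq r < m$. Every element of $\Sigma_n$ is a product of $k$ elements of $\Sigma_m$ and one of $\Sigma_r$. Thus at most $2(2A)^{-k}A^{k + 1}e^{\omega n}$ elements of $\Sigma_n$ satisfy $\|\gamma\| < \lambda mk/8 - m$. The lemma follows with $\rho = \lambda/18$.
\end{proof}

Fix $\rho$ to be the constant provided by Lemma \ref{lem:progress}.

\section{Coding of the geodesic words}
\label{sec:coding}
Fix a total order on $S$, and let $\prec$ order words first by length and then lexicographically. Denote by $[\gamma]$ the least word with value $\gamma$, and let $\mathcal L = \{[\gamma]: \gamma \in \Gamma\}$. Words in $\mathcal L$ are geodesic, and their subwords lie in $\mathcal L$. We decompose them in the manner of Kesten's irreducible bridges \cite{Kes63}.

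\subsection{Cut times}
Let $R \in \mathbb N$ be a constant which we fix after Lemma \ref{lem:junction}.

\begin{definition}[Cut time]
A \emph{defect} of a word $w$ is an interval $[i, j] \subset [0, |w|]$ with integer endpoints such that
\[
j - i \geq R, \qquad \|w_i^{-1}w_j\| < \rho(j - i + R).
\]
A \emph{cut time} of $w$ is an integer in $[0, |w|]$ which belongs to no defect.
\end{definition}

If $0$ is a cut time of $w$, then $w$ is $(\rho, R)$-escaping. If $|w|$ is a cut time, then $w^{-1}$ is $(\rho, R)$-escaping. We will repeatedly use the following observation.
\begin{itemize}
\item[$(*)$] If $|u|$ is a cut time of $uv$, then the cut times of $uv$ are exactly those of $u$ together with those of $v$ shifted by $|u|$.
\end{itemize}

\begin{lemma}
\label{lem:tail}
If $R$ is sufficiently large, then there exist $\eta_0, C > 0$ such that for all $n \geq 0$, at most $Ce^{(\omega - \eta_0)n}$ words of length $n$ in $\mathcal L$ have no cut time in $(0, n)$.
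\end{lemma}

\begin{proof}
For such a word, take a minimal cover of $\{1, \dotsc, n - 1\}$ by defects, ordered from left to right. The odd numbered defects are pairwise disjoint, and so are the even numbered ones. One of these two families has total length at least $(n - 1)/4$, and it has at most $n/R$ members.

Such a family is determined by its endpoints, so there are at most $e^{\epsilon_R(n + 1)}$ of them, where $\epsilon_R \to 0$ as $R \to \infty$. Since $\rho(\ell + R) \leq 2\rho\ell$ for $\ell \geq R$, Lemmas \ref{lem:growth} and \ref{lem:progress} show that a given family occurs for at most $A(AC_1)^{n/R}e^{\omega n - \eta_1(n - 1)/4}$ words. The lemma follows since $A$, $C_1$, and $\eta_1$ do not depend on $R$.
\end{proof}

\begin{lemma}
\label{lem:junction}
If $R$ is sufficiently large, then the following holds. Let $u$ and $v$ be $(\rho, R)$-escaping words of length at least $R$ with $|u_R^{-1}v_R| = 2R$. Then $(u_s|v_t) \leq \rho R/2$ for all $s, t \geq R$.
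\end{lemma}

\begin{proof}
Suppose not. For large $R$, Lemma \ref{lem:escaping} and \eqref{eq:hyp} give
\[
(u_R|v_R) \geq \min\{\rho R/2, \rho R - C_\rho\} - 2\delta \geq \rho R/3.
\]
So the paths $u_0, \dotsc, u_R$ and $v_0, \dotsc, v_R$ cross $[\rho R/6, \rho R/3]$ for $\varphi_{v_R}$. Lemma \ref{lem:meeting} with $\theta = 6/\rho$ gives $i, j \in [\rho R/6, R]$ with $|u_i^{-1}v_j| \leq D$, where $D$ does not depend on $R$. But $|u_i^{-1}v_j| = i + j$ by hypothesis, which is a contradiction for large $R$.
\end{proof}

Fix $R$ such that Lemmas \ref{lem:tail} and \ref{lem:junction} hold.

\subsection{The graph of follower sets}
For a word $u$, define
\[
\Fol(u) = \{v: uv \in \mathcal L \text{ and $|u|$ is a cut time of } uv\}.
\]
This set is closed under taking prefixes. It is nonempty if and only if $u \in \mathcal L$ and $|u|$ is a cut time of $u$. The next proof adapts Cannon's argument for cone types \cite{Can84}.

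\begin{proposition}
\label{pro:finite}
The collection $\mathcal A$ of nonempty sets of the form $\Fol(u)$ is finite.
\end{proposition}

\begin{proof}
Fix $D$ from Lemma \ref{lem:bottleneck} for $G = \rho R/2$. It suffices to consider words $u$ with $|u| \geq R$ and $\Fol(u) \neq \varnothing$. Define the type of $u$ to consist of
\begin{enumerate}
\item the last $R$ letters of $u$;
\item the words of length at most $R$ in $\Fol(u)$;
\item for each $z \in B_D$, the set of pairs of words $(y, v)$ with $[\bar uz]y \prec uv$.
\end{enumerate}
The lengths of $[\bar uz]$ and $u$ differ by at most $D$. The set in (3) is determined by this difference and one more datum. If neither word is a prefix of the other, the datum is their lexicographic order. Otherwise, it is the leftover suffix, which has length at most $D$. Hence there are finitely many types.

Let $u$ and $u'$ have the same type, and let $v \in \Fol(u)$. We show that $v \in \Fol(u')$. By (2), we may assume $|v| > R$, and the prefix of $v$ of length $R$ lies in $\Fol(u')$. Thus Lemma \ref{lem:junction} applies to $w = (u')^{-1}$ and $v$.

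Suppose that a defect of $u'v$ contains the junction, with $s \geq 0$ letters before it and $t \geq 0$ letters after it. By (2), we have $t > R$. By (1), we have $s > R$, as otherwise $uv$ would have the same defect. Since $0$ is a cut time of both $w$ and $v$, we get
\[
\|w_s^{-1}v_t\| = \|w_s\| + \|v_t\| - 2(w_s|v_t) \geq \rho(s + R) + \rho(t + R) - \rho R,
\]
contrary to the definition of a defect. So $|u'|$ is a cut time of $u'v$.

By Lemma \ref{lem:bottleneck}, the geodesic spelled by $[\bar u'\bar v]$ passes through $\bar u'z$ for some $z \in B_D$. Thus $[\bar u'\bar v] = [\bar u'z]y$ with $\bar y = z^{-1}\bar v$. If $u'v \notin \mathcal L$, then $[\bar u'z]y \prec u'v$, and so $[\bar uz]y \prec uv$ by (3). The last two words have the same value, which contradicts $uv \in \mathcal L$.
\end{proof}

Call $w \in \mathcal L$ \emph{initial} if its only cut time is $|w|$, \emph{final} if its only cut time is $0$, and \emph{irreducible} if it is nonempty and its cut times are exactly $0$ and $|w|$. Let $a = \Fol(u) \in \mathcal A$ and let $p \in a$ be irreducible. By $(*)$,
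\[
\Fol(up) = \{v: pv \in a \text{ and $|p|$ is a cut time of } pv\}.
\]
This set $b$ is nonempty and depends only on $a$ and $p$. We draw an edge $p: a \to b$, which makes $\mathcal A$ the vertex set of a directed graph.

By $(*)$ again, cutting at all cut times identifies the words in $\mathcal L$ having a cut time with the sequences
\begin{equation}
\label{eq:decomposition}
(u, p_1, \dotsc, p_k, v), \qquad k \geq 0,
\end{equation}
where $u$ is initial, $p_1, \dotsc, p_k$ is an edge path from $\Fol(u)$ to some $b \in \mathcal A$, and $v \in b$ is final. Moreover, the word $p_1 \dotsb p_k$ read along any edge path lies in $\mathcal L$, and its cut times are its two ends and the junctions. In particular, distinct edge paths from a given vertex have distinct values in $\Gamma$.

\section{Twisted transfer operators and their uniform spectral bounds}
\label{sec:transfer}
\begin{definition}[Twisted transfer operator]
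For a unitary representation $(\pi, \mathcal H)$ of $\Gamma$, define the operator $\mathcal M_\pi(z)$ on $\mathcal H^{\mathcal A}$ by
\[
(\mathcal M_\pi(z)\xi)_a = \sum_{b \in \mathcal A}\sum_{p: a \to b} z^{|p|}\pi(\bar p)\xi_b.
\]
For a strongly connected component $\mathcal C \subset \mathcal A$, denote by $\mathcal M_\pi^{\mathcal C}(z)$ the corresponding diagonal block.
\end{definition}

By Lemma \ref{lem:tail}, $\mathcal M_\pi(z)$ is holomorphic, bounded, and Lipschitz on the disk $|z| \leq e^{-\omega + \eta_0/2}$, with bounds independent of $\pi$. Write $\mathcal M_1$ for the matrix attached to the trivial representation. For $0 < r < e^{-\omega}$, the entries of $\sum_k \mathcal M_1(r)^k$ are at most $\sum_n r^n\#\Sigma_n < \infty$. By continuity, each $\mathcal M_1^{\mathcal C}(e^{-\omega})$ has spectral radius at most $1$. We call $\mathcal C$ and its vertices \emph{maximal} if equality holds.

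Let $\mathcal C$ be maximal. The Perron--Frobenius theorem provides a positive vector $(h_a)_{a \in \mathcal C}$ fixed by $\mathcal M_1^{\mathcal C}(e^{-\omega})$. Then
\begin{equation}
\label{eq:chain}
P(p: a \to b) = e^{-\omega|p|}h_b/h_a
\end{equation}
defines an irreducible Markov chain on $\mathcal C$. Denote its stationary probability vector by $(\nu_a)_{a \in \mathcal C}$.

The following is our main technical theorem.

\begin{theorem}
\label{thm:spectral}
There exist a finite index normal subgroup $\Gamma_0 \lhd \Gamma$ with a finite symmetric generating set $S_0$, and $C > 0$, such that for all $\pi$ with an $(S_0, \kappa)$-gap, components $\mathcal C$, and $|z| = e^{-\omega}$, the operator $1 - \mathcal M_\pi^{\mathcal C}(z)$ has an inverse of norm at most $C\kappa^{-2}$.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{thm:spectral} implies Theorem \ref{thm:main}]
For $|z| < e^{-\omega}$, the Neumann series of $\mathcal M_\pi(z)$ converges, and \eqref{eq:decomposition} gives
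\begin{equation}
\label{eq:series}
\sum_{\gamma \in \Gamma} z^{|\gamma|}\pi(\gamma) = E(z) + \sum_{a, b \in \mathcal A} I_a(z)\big((1 - \mathcal M_\pi(z))^{-1}\big)_{ab}J_b(z).
\end{equation}
Here $E$, $I_a$, and $J_b$ are the sums of $z^{|w|}\pi(\bar w)$ over, respectively, the words in $\mathcal L$ with no cut time, the initial words with $\Fol(w) = a$, and the final words in $b$. By Lemma \ref{lem:tail}, they are holomorphic and bounded independently of $\pi$ for $|z| \leq e^{-\omega + \eta_0/2}$.

Fix a sufficiently small $0 < c < \frac{1}{2}\min\{\eta_0, \omega\}$. By Theorem \ref{thm:spectral} and the Lipschitz bound, each $1 - \mathcal M_\pi^{\mathcal C}(z)$ has an inverse of norm at most $2C\kappa^{-2}$ for $e^{-\omega} \leq |z| \leq e^{-\omega + c\kappa^2}$. As $1 - \mathcal M_\pi(z)$ is block triangular, it has an inverse of norm $O(\kappa^{-2\#\mathcal A})$ there. So \eqref{eq:series} extends holomorphically to a neighborhood of the disk $|z| \leq e^{-\omega + c\kappa^2}$. Cauchy's estimate gives
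\[
\bigg\|\sum_{\gamma \in \Sigma_n}\pi(\gamma)\bigg\|_{\mathrm{op}} = O\big(\kappa^{-2\#\mathcal A}e^{(\omega - c\kappa^2)n}\big).
\]
Summing over the radii gives the same bound for $B_n$. We conclude using $\#B_n \geq \#\Sigma_n \geq e^{\omega n}$.
\end{proof}

\section{Finite index of the return trajectory subgroups}
\label{sec:return}
Throughout this section, fix a maximal vertex $a$. A \emph{loop} is the word read along a nonempty edge path from $a$ to $a$. If $\alpha$ is a loop, then $\alpha \in \mathcal L$, and both $\alpha$ and $\alpha^{-1}$ are $(\rho, R)$-escaping. Let $\Lambda < \Gamma$ be the subgroup generated by the values of loops. The following is our version of the subgroups introduced in \cite{Sar20}.

\begin{definition}[Return trajectory subgroup]
The \emph{return trajectory subgroup} $H(a) < \Lambda$ consists of the products $\bar\alpha_1^{\epsilon_1} \dotsb \bar\alpha_k^{\epsilon_k}$, where $\alpha_1, \dotsc, \alpha_k$ are loops, $\epsilon_i \in \{\pm 1\}$, and $\sum_i \epsilon_i|\alpha_i| = 0$.
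\end{definition}

\begin{theorem}
\label{thm:index}
The subgroup $H(a)$ has finite index in $\Gamma$.
\end{theorem}

We begin with some notation. An \emph{excursion} is a loop which visits $a$ only at its ends. Let $\Omega_k$ be the set of concatenations of $k$ excursions. These sets are pairwise disjoint. By \eqref{eq:chain}, the weights $e^{-\omega|\alpha|}$ form a probability measure on $\Omega_k$, under which the $k$ excursions are independent and identically distributed. The mean length $\mu \geq 1$ of an excursion is finite by Proposition \ref{pro:finite} and Lemma \ref{lem:tail}. The \emph{weight} of a set of words or group elements is the sum of $e^{-\omega|\cdot|}$ over the set. By Lemma \ref{lem:growth}, the weight of $B_r$ is at most $A(r + 1)$.

Let $\Gamma$ act on the right on $Y = \Lambda \backslash \Gamma$, and let $y_0 \in Y$ be the trivial coset. Fix $c_0$ and $D$ from Lemma \ref{lem:meeting} for $\theta = 24\mu/\rho$, and fix $\epsilon = c_0\rho/9$. Fix $E \in \mathbb N$ such that
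\begin{equation}
\label{eq:long}
\sum_{\alpha \in \Omega_1,\ |\alpha| > E} |\alpha|e^{-\omega|\alpha|} \leq \epsilon/8.
\end{equation}
Call an excursion \emph{long} if its length exceeds $E$. Call a time $t$ \emph{deep} for a loop $\alpha$ if $y_0\alpha_t \notin y_0B_E$. Deep times occur only inside long excursions. Define
\[
\mathcal U(N) = \bigcup_{N < k \leq 2N}\{\alpha \in \Omega_k: |\alpha| \leq 8\mu N \text{ and $\alpha$ has at most $\epsilon N$ deep times}\}.
\]
By Markov's inequality, each of the two conditions fails with probability at most $\frac{1}{4}$ in each $\Omega_k$. Hence $\mathcal U(N)$ has weight at least $N/2$.

\begin{lemma}
\label{lem:wander}
There exists a finite set $Y_1 \subset Y$ with the following property. Let $\beta$ be an infinite concatenation of independent random excursions. For all $y \in Y \setminus Y_1$, the probability that
\begin{equation}
\label{eq:rare}
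\#\{0 \leq s \leq N: y\beta_s \in y_0B_{E + D}\} \leq \epsilon N
\end{equation}
tends to $1$ as $N \to \infty$.
\end{lemma}

\begin{proof}
Let $Y_2 = y_0B_{2E + D}$, and let $Y_1$ be the union of the finite $\Lambda$-orbits which meet $Y_2$. Let $y \notin Y_1$. The times counted in \eqref{eq:rare} lie in the first $N + 1$ excursions. By \eqref{eq:long} and the law of large numbers, the long excursions contribute at most $\epsilon N/2$ of them with probability tending to $1$. Any other excursion contributes at most $E$ times, and none unless it starts at a point of $Y_2$. So it suffices to show that
\[
\frac{1}{N}\sum_{k = 0}^{N}\mathbb P(yZ_k \in Y_2) \to 0,
\]
where $Z_k \in \Lambda$ is the value of the first $k$ excursions.

This is trivial if $y\Lambda$ does not meet $Y_2$. Otherwise, $y\Lambda$ is infinite. The Markov operator of the walk on $\ell^2(y\Lambda)$ is an average of unitary operators. By strict convexity, a vector fixed by it is fixed by every excursion, hence by $\Lambda$, and so it is zero. The claim follows from the mean ergodic theorem applied to the indicator function of $Y_2 \cap y\Lambda$.
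\end{proof}

For Cannon's automaton in a hyperbolic group, the analogue of the next proposition, and the use of Neumann's lemma to prove it, go back to \cite{GMM18}. Our edges have unbounded length, so the rest of the argument is different.

\begin{proposition}
\label{pro:loops}
The subgroup $\Lambda$ has finite index in $\Gamma$.
\end{proposition}

\begin{proof}
Suppose that $Y$ is infinite. Fix $T$, $\tau$, and $K$ from Lemma \ref{lem:extension}. The elements $f \in \Gamma$ with $y_0Tf \cap Y_1 \neq \varnothing$ form a finite union of cosets of subgroups of infinite index. By Neumann's lemma \cite{Neu54}, such a union is not all of $\Gamma$. So we can fix $f$ with $y_0Tf \cap Y_1 = \varnothing$. The constants $C_f, c_f > 0$ below may depend on $f$ but not on any later choice.

Let $J \in \mathbb N$. Choose integers $N_1 < \dotsb < N_J$ with $N_1$ and all the ratios $N_{j + 1}/N_j$ sufficiently large. Let $\mathcal V$ be the set of $\beta \in \bigcup_{N_J < k \leq 2N_J}\Omega_k$ such that $|\beta| \leq 8\mu N_J$ and \eqref{eq:rare} holds for all $y \in y_0Tf$ and $N \in \{N_1, \dotsc, N_J\}$. By Markov's inequality and Lemma \ref{lem:wander}, $\mathcal V$ has weight at least $N_J/2$. Define
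\[
\mathcal G_j = \{\bar\alpha\,\tau(\bar\alpha, f\bar\beta)f\bar\beta: \alpha \in \mathcal U(N_j), \ \beta \in \mathcal V\} \subset B_{16\mu N_J + C_f}.
\]

\emph{Step 1: each $\mathcal G_j$ has weight at least $c_fN_J$.} Let $x = \bar\alpha\tau f\bar\beta \in \mathcal G_j$. The words $\alpha^{-1}$ and $[\tau f]\beta$ are $(\rho/2, R')$-escaping for some $R'$ depending only on $f$, and their values have Gromov product at most $K$. By Lemma \ref{lem:bottleneck}, $\bar\alpha$ lies within distance $C_f$ of the geodesic spelled by $[x]$. Since $|\alpha| \leq 8\mu N_j$, and since $x$, $\bar\alpha$, and $\tau$ determine $(\alpha, \beta)$, the element $x$ arises from at most $C_fN_j$ pairs. Also $|x| \leq |\alpha| + |\beta| + C_f$. The claim follows as the product of the weights of $\mathcal U(N_j)$ and $\mathcal V$ is at least $N_jN_J/4$.

\emph{Step 2: the sets $\mathcal G_j$ are pairwise disjoint.} Suppose that
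\[
x = \bar\alpha\tau f\bar\beta = \bar\alpha'\tau'f\bar\beta'
\]
with $\alpha \in \mathcal U(N_i)$, $\alpha' \in \mathcal U(N_j)$, and $i < j$. Put $N = N_j$ and $g = \bar\alpha\tau f$. By the choice of the scales, $|g| \leq \rho N/10$. As $\alpha'$ is escaping and $|\alpha'| > N$, we have
\[
\varphi_x(\bar\alpha') \geq \|\bar\alpha'\| - K \geq \rho N - K.
\]
Moreover, $\varphi_x(g) \leq \rho N/10$, and Lemma \ref{lem:escaping} gives
\[
\varphi_x(g\beta_N) = (g\beta_N|g\bar\beta) \geq (\beta_N|\bar\beta) - \|g\| \geq 9\rho N/10 - C_\rho.
\]
Thus the paths $(\alpha_t')_{0 \leq t \leq |\alpha'|}$ and $(g\beta_s)_{0 \leq s \leq N}$ both cross $[\rho N/3, 2\rho N/3]$ for $\varphi_x$, and both have length at most $8\mu N$. Lemma \ref{lem:meeting} provides at least $3\epsilon N$ pairs $(t, s)$, with distinct $t$ and distinct $s$, such that $g\beta_s \in \alpha_t'B_D$. At most $\epsilon N$ of the times $t$ are deep for $\alpha'$. For the other pairs, using $y_0\bar\alpha = y_0$, we have
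\[
y_0\tau f\beta_s = y_0g\beta_s \in y_0B_{E + D}.
\]
This holds for at least $2\epsilon N$ values of $s$, which contradicts $\beta \in \mathcal V$.

The two steps give $Jc_fN_J \leq A(16\mu N_J + C_f + 1)$. This is false for large $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
Let $\tilde\Lambda < \Lambda \times \mathbb Z$ be generated by the pairs $(\bar\alpha, |\alpha|)$ for loops $\alpha$, so that $H(a) = \{\gamma: (\gamma, 0) \in \tilde\Lambda\}$. If $(1, n) \in \tilde\Lambda$ for some $n \geq 1$, then $[\Lambda : H(a)] \leq n$, and we are done by Proposition \ref{pro:loops}. Otherwise, $\tilde\Lambda$ is the graph of a homomorphism $\chi: \Lambda \to \mathbb Z$ with $\chi(\bar\alpha) = |\alpha|$ for all loops. We show that this is impossible.

By Proposition \ref{pro:loops}, we can now take $T \subset \Lambda$ in Lemma \ref{lem:extension}. For $\alpha, \beta \in \mathcal U(N)$, put $\tau = \tau(\bar\alpha, \bar\beta^{-1})$ and $x = \bar\alpha\tau\bar\beta^{-1} \in \Lambda$. Lemma \ref{lem:bottleneck}, applied to $\alpha^{-1}$ and $[\tau]\beta^{-1}$, shows that $\bar\alpha$ is within bounded distance of the geodesic spelled by $[x]$. Hence
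\[
|x| = |\alpha| + |\beta| + O(1), \qquad \chi(x) = |\alpha| - |\beta| + O(1).
\]
So $x$ determines $|\alpha|$ up to $O(1)$, and therefore it arises from $O(1)$ pairs $(\alpha, \beta)$. It follows that $B_{16\mu N + O(1)}$ has weight at least a constant multiple of $N^2$. For large $N$, this contradicts Lemma \ref{lem:growth}.
\end{proof}

\section{Proofs of Theorem \ref{thm:spectral} and the applications}
\label{sec:proofs}
\begin{proof}[Proof of Theorem \ref{thm:spectral}]
By Proposition \ref{pro:finite} and Theorem \ref{thm:index}, we can fix a finite index normal subgroup $\Gamma_0 \lhd \Gamma$ contained in $H(a)$ for all maximal vertices $a$. Fix a finite symmetric generating set $S_0$ of $\Gamma_0$. Let $\pi$ have an $(S_0, \kappa)$-gap, and let $z = e^{-\omega + i\vartheta}$.

If $\mathcal C$ is not maximal, then the Neumann series of $\mathcal M_\pi^{\mathcal C}(z)$ is dominated entrywise by that of $\mathcal M_1^{\mathcal C}(e^{-\omega})$, which converges. So let $\mathcal C$ be maximal. For a word $w$, define the unitary operator $U_w = e^{i\vartheta|w|}\pi(\bar w)$. Conjugating $\mathcal M_\pi^{\mathcal C}(z)$ by the diagonal matrix $(h_a)$ gives the operator
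\[
(\mathcal N\xi)_a = \sum_{b \in \mathcal C}\sum_{p: a \to b}P(p: a \to b)U_p\xi_b.
\]
Equip $\mathcal H^{\mathcal C}$ with the equivalent Hilbert norm $\|\xi\|^2 = \sum_a \nu_a\|\xi_a\|^2$. Expanding the squares and using the stationarity of $\nu$, we obtain
\[
\mathcal E(\xi) := \sum_{a, b \in \mathcal C}\sum_{p: a \to b}\nu_aP(p: a \to b)\|U_p\xi_b - \xi_a\|^2 = 2\Re\langle (1 - \mathcal N)\xi, \xi\rangle.
\]

For a loop $\alpha$ at $a$, the triangle inequality along its edges gives $\|U_\alpha^{\pm 1}\xi_a - \xi_a\| \leq C_\alpha\mathcal E(\xi)^{1/2}$, where $C_\alpha$ does not depend on $\pi$ or $\vartheta$. Each $s \in S_0$ lies in $H(a)$. So $\pi(s)$ is a fixed product of operators $U_\alpha^{\pm 1}$, because the phases cancel. Therefore
\[
\kappa\|\xi_a\| \leq \max_{s \in S_0}\|\pi(s)\xi_a - \xi_a\| \leq C'\mathcal E(\xi)^{1/2} \qquad \text{for all $a \in \mathcal C$},
\]
with $C'$ independent of $\pi$ and $\vartheta$. Thus $\Re\langle (1 - \mathcal N)\xi, \xi\rangle \geq \frac{\kappa^2}{2(C')^2}\|\xi\|^2$, and the theorem follows from the Lax--Milgram lemma.
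\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:congruence}]
As $\mathbf G$ is connected, the finitely generated group $\Phi(\Gamma_0)$ is Zariski dense. By strong approximation \cite{Nor87}, there exists $q_0$ such that it surjects onto $G_q = \mathbf G(\mathbb Z/q\mathbb Z)$ for all $q$ coprime to $q_0$. By \cite[Theorem 1]{GV12}, after enlarging $q_0$, the Cayley graphs of the $G_q$ with respect to $\Phi(S_0)$ form expanders for square-free $q$ coprime to $q_0$. Equivalently, the representations of $\Gamma$ on the mean zero subspaces of $\ell^2(G_q)$ have an $(S_0, \kappa)$-gap with $\kappa$ independent of $q$. If $\Phi(\Gamma)$ has property (T), then so does $\Phi(\Gamma_0)$, and the same holds for all $q$ coprime to $q_0$. Now apply Theorem \ref{thm:main} to the vector $\mathbf 1_{\{1\}} - \frac{1}{\#G_q}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sieve}]
We argue as in \cite{BGS10}. Let $\beta(q)$ be the proportion of zeros of $F$ in $G_q$. It is multiplicative on square-free $q$ coprime to $q_0$. The Lang--Weil estimate gives $\beta(p) = r/p + O(p^{-3/2})$, and we enlarge $q_0$ so that $\beta(p) < 1$ for $p \nmid q_0$. By Theorem \ref{thm:congruence},
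\[
\sigma_n\{\gamma: q \mid F(\Phi(\gamma))\} = \beta(q) + O\big(q^{d^2}e^{-\eta n}\big).
\]
The error terms for $q \leq e^{\eta n/(2d^2 + 2)}$ sum to $O(e^{-\eta n/2})$. Let $z = e^{\epsilon n}$ for a sufficiently small $\epsilon > 0$. By the fundamental lemma of sieve theory \cite[Chapter 6]{IK04}, the set of $\gamma$ for which $F(\Phi(\gamma))$ has no prime factor $p < z$ with $p \nmid q_0$ has $\sigma_n$-measure $\asymp n^{-r}$. On this set, $0 < |F(\Phi(\gamma))| \leq e^{O(n)}$, so the number of distinct prime factors is bounded. This proves the lower bound.

If all the $|F_j(\Phi(\gamma))|$ are prime, then either $\gamma$ lies in this sifted set or $|F_j(\Phi(\gamma))| < z$ for some $j$. Take a prime $p \in [z^2, 2z^2]$. Each fiber of $F_j$ in $G_p$ has proportion $O(1/p)$. So the second alternative has measure $O(z/p + p^{d^2}e^{-\eta n}) = O(1/z)$, which proves the upper bound.
\end{proof}

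\begin{proof}[Proof of Theorem \ref{thm:mcg}]
We apply Theorem \ref{thm:congruence} to the surjection $\Phi: \Mod_g \to \Sp_{2g}(\mathbb Z)$. By the Mayer--Vietoris sequence, $H_1(M_\gamma, \mathbb F_p) = \mathbb F_p^{2g}/(L + \Phi(\gamma)L')$ for two fixed Lagrangian subspaces $L$ and $L'$. The group $\Sp_{2g}(\mathbb F_p)$ acts transitively on the $\prod_{i = 1}^g(p^i + 1)$ Lagrangian subspaces, of which $p^{g(g + 1)/2}$ are transverse to $L$. This proves (1). Taking $p \asymp e^{\epsilon n}$ in (1) for a small $\epsilon > 0$ proves the first assertion of (2).

For the second assertion, let $\Omega(p) \subset \Sp_{2g}(\mathbb F_p)$ be the set of elements with irreducible characteristic polynomial, and let $d_p$ be its proportion. By Chavdarov \cite{Cha97}, there exist $d_0 > 0$ and $p_0 > q_0$ such that $d_p \geq d_0$ for all $p \geq p_0$. Let $\mathcal P$ be the set of primes in $[p_0, z]$, where $z = e^{\eta n/(16g^2)}$, and put
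\[
V(\gamma) = \sum_{p \in \mathcal P}\big(\mathbf 1_{\Omega(p)}(\Phi(\gamma) \bmod p) - d_p\big).
\]
Theorem \ref{thm:congruence} for products of two distinct primes gives
\[
\int V^2 \, d\sigma_n \leq \#\mathcal P + O\big((\#\mathcal P)^2z^{8g^2}e^{-\eta n}\big).
\]
If the characteristic polynomial of $\Phi(\gamma)$ is reducible, then $|V(\gamma)| \geq d_0\#\mathcal P$. By Chebyshev's inequality, such $\gamma$ have measure $O(1/\#\mathcal P + e^{-\eta n/2})$, which is exponentially small.
\end{proof}

\end{document}
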